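\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\A{{\cal A}}
\def\B{{\cal B}}
\def\F{{\cal F}}
\def\H{{\cal H}}
\def\K{{\cal K}}
\def\M{{\cal M}}
\def\N{{\cal N}}
\def\Q{{\cal Q}}
\def\RR{{\mathbb R}}
\def\Om{\Omega}
\def\e{\varepsilon}
\def\la{\lambda}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\title{Wedge Algebras,\\
Bell Correlations at Any Distance\\
and Boltzmann Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the vacuum of a quantum field theory with positive energy and
wedge duality violates the CHSH inequality between two spacelike separated
wedges, however large their distance, and hence between suitable bounded
regions arbitrarily far apart. No filtering or post-selection is involved.
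For the free massive scalar field this answers a question of Verch. The proof
applies to every non-trivial Borchers triple: we find in the wedge algebra
operators that resemble the creation operators of the full Fock space. On the
full Fock space itself we construct a Borchers triple whose vacuum
approximates, across any gap, all commuting operator correlations.
\end{abstract}

\section{Introduction}
The aim of this paper is to decide whether the Bell correlations of the vacuum
have finite range. Our final example adapts the construction by D'Antoni, Longo
and Radulescu \cite{DLR} of nets of von Neumann algebras with Boltzmann
statistics.

Given commuting von Neumann algebras $\A$, $\B$ and the vacuum vector $\Om$, put
$$
\beta(\A,\B)=\sup\ \tfrac12\big(\Om,[A_1(B_1+B_2)+A_2(B_1-B_2)]\Om\big),
$$
where $A_i\in\A$ and $B_j\in\B$ are selfadjoint contractions. The CHSH
inequality is the statement $\beta\leq1$. Summers and Werner proved that
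$\beta=\sqrt2$ for complementary wedges, and that in a theory with a mass gap
$\beta-1$ decays at least exponentially with the distance \cite{SW1}. The
violation survives a small separation, cf.\ \cite{SW2}. Verch asked in 2002
whether some violation remains for regions arbitrarily far apart, for
definiteness for the free massive scalar field. This is Problem 12 in the list
\cite{KW}, and as far as we know it has remained open.

It is known that at any distance the vacuum is entangled \cite{HC} and
distillable \cite{VW}, and that it is a limit of states violating the
inequality \cite{HC}. Reznik, Retzker and Silman obtained a violation at any
distance with a pair of detectors, after local filtering \cite{RRS}. None of
these facts implies $\beta>1$.

We answer the question in the affirmative, independently of the model. If $\M$
is the algebra of any non-trivial Borchers triple and $\M(a)$ is its translate
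by a vector $a$ in the wedge, then
$$
\beta(\M(a),\M')>1
$$
(Theorem \ref{main}). For a local net with wedge duality, in any dimension, the
observables can be taken in two double cones (Corollary \ref{local}). The size
of the double cones depends on their distance; we do not treat regions of fixed
size.

The operators in our proof resemble the Boltzmann creation operators of \cite{DLR},
which, unlike the Bose ones, are isometries. At large modular energy a field on
the full Fock space is almost equal to its creation part, and the left and right
fields then support a Bell test based on rare events, of the kind introduced by
Eberhard \cite{Eb} and Hardy \cite{Ha}. We show that approximate creation
operators of this sort exist in every Borchers triple. Their modular energy
tends to infinity while their energy stays bounded, so the gap between the two
observers costs only a fixed factor.

Finally we use the Fock space construction itself to see how large the long
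range correlations can be. We exhibit a Borchers triple with unique vacuum whose
vacuum correlations across any gap are dense among all commuting operator
correlations (Theorem \ref{universal}). By \cite{MIP}, some of them are not
limits of tensor product correlations. The question whether such correlations
can occur in a relativistic theory is discussed in \cite{ScW,CQK}. Our example
answers it for wedge-local theories only.

\section{General properties of Borchers triples}
We use the light-cone coordinates $a=(a_+,a_-)$, $a_\pm=a^1\pm a^0$, on $\RR^2$,
so that the right wedge is $W=\{a: a_\pm>0\}$. A \emph{Borchers triple}
$(\M,U,\Om)$ consists of a von Neumann algebra $\M$ on a Hilbert space $\H$, a
strongly continuous unitary representation $U$ of $\RR^2$ and a unit vector
$\Om$, subject to the following conditions.
\begin{description}
\item[\textnormal{\textsc{1. Isotony}:}] \emph{The algebra
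$\M(a)=U(a)\M U(a)^*$ is contained in $\M$ for $a\in\overline W$.}
\item[\textnormal{\textsc{2. Spectrum condition}:}]
\emph{$U(a)=e^{i(a_+P_+-a_-P_-)}$ with $P_\pm\geq0$.}
\item[\textnormal{\textsc{3. Vacuum}:}] \emph{$\Om$ is $U$-invariant, and it is
cyclic and separating for $\M$.}
\end{description}
The triple is \emph{non-trivial} if the energy $P_0=P_++P_-$ is not zero. We
assume neither uniqueness of the vacuum nor existence of observables in bounded
regions.

Let $\Delta=e^{-K}$ and $J$ be the modular objects of $(\M,\Om)$, and put
$\sigma_t=\mathrm{Ad}\,\Delta^{it}$, $\alpha_a=\mathrm{Ad}\,U(a)$. The modular
operator of $\M(a)$ is $\Delta_a=e^{-K_a}=U(a)\Delta U(a)^*$. We let $\M$ act on
the right by $\xi x=Jx^*J\xi$, so that
$$
\Om x=\Delta^{1/2}x\Om,\qquad \|\Om x\|=\|x^*\Om\|,\qquad x\in\M .
$$
Spectral projections are denoted by $\chi(\cdot)$. We shall use two classical
results.
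\begin{Thm}\label{known}
$(i)$ \emph{(Borchers \cite{Bo})} With
$\Lambda(t)a=(e^{-2\pi t}a_+,e^{2\pi t}a_-)$ one has
$$
\Delta^{it}U(a)\Delta^{-it}=U(\Lambda(t)a),\qquad JU(a)J=U(-a).
$$
$(ii)$ \emph{(Tomita, see \cite[Lemma 2.5.12]{BR})} Let $\Om$ be cyclic and
separating for a von Neumann algebra $\N$, with modular operator $\Delta_\N$.
For $x'\in\N'$ and $\mu>0$ there is $c\in\N$ with
$$
c\Om=\mu(\Delta_\N+\mu)^{-1}x'\Om,\qquad \|c\|\leq\tfrac12\mu^{1/2}\|x'\| .
$$
\end{Thm}
Part $(i)$ gives $\sigma_t(\M(a))=\M(\Lambda(t)a)$ and
\begin{gather}
\Delta_{-a}^{it}=U(\Lambda(t)a-a)\Delta^{it},\qquad
J\Delta_aJ=\Delta_{-a}^{-1},\label{shift}\\
\Om\,\alpha_b(x)=U(-b)(\Om x),\qquad x\in\M,\ b\in\overline W.\label{right}
\end{gather}
We also record two elementary inequalities. For $u\in\RR$ and $|t|\leq1$,
\begin{equation}\label{elem}
\max\{|1-e^{itu}|,\ 1-e^{-u^2/2}\}\leq\min\{2,|u|\}\leq4\,|1-e^{-u/2}| .
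\end{equation}
Since $2-2u^{-1}\sin u\geq1$ for $|u|\geq2$, every selfadjoint $X$ satisfies
\begin{equation}\label{tail}
\|\chi(|X|>2/\eta)\xi\|^2\leq\frac1\eta\int_0^\eta\|(e^{itX}-1)\xi\|^2dt,
\qquad\eta>0 .
\end{equation}

Our criterion for a violation is a form of the Clauser--Horne inequality
\cite{CH}.
\begin{Lemma}\label{test}
Let $\A$ and $\B$ be commuting von Neumann algebras. Suppose that a contraction
$c\in\A$, a projection $q\in\A$, an operator $y\in\B$ and a number $\kappa>0$
satisfy $\|y\|+\kappa\leq1$ and
\begin{equation}\label{gainloss}
\|yc\Om\|^2+\|(y-\kappa)c\Om\|^2-\|c\Om\|^2>\|y\Om-\kappa q\Om\|^2 .
\end{equation}
Then $\beta(\A,\B)>1$.
\end{Lemma}
\begin{proof}
The operators $e=c^*c$, $b_1=y^*y$ and $b_2=(y-\kappa)^*(y-\kappa)$ lie between
$0$ and $1$. Put $A_1=1-2e$, $A_2=1-2q$ and $B_j=1-2b_j$. Then
$$
A_1(B_1+B_2)+A_2(B_1-B_2)=2+4\big[eb_1+eb_2-e\big]-4\big[(1-q)b_1+qb_2\big].
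$$
The expectation of the first bracket is the left side of (\ref{gainloss}). That
of the second is $\|(1-q)y\Om\|^2+\|q(y-\kappa)\Om\|^2$, which is the right side.
\end{proof}

\subsection{Boltzmann creation operators in an arbitrary triple}
We first describe a model for comparison. Let $H$ be a standard real subspace
of a one-particle space, with Tomita operator $S_H$. The algebras of \cite{DLR},
which are free Araki--Woods factors \cite{S1}, are generated by the fields
$s(h)=\ell(h)+\ell(h)^*$, $h\in H$, where $\ell(h)$ is the left creation operator
on the full Fock space. They contain $v=\ell(h)+\ell(S_Hh)^*$ for $h\in H+iH$.
Take a unit vector $h$ on which $S_H^*S_H$ is close to a small number $\la$. Then
$v$ is within about $\la^{1/2}$ of the isometry $\ell(h)$, and
$\Om v\approx\la^{1/2}v\Om$. One can let $\la\to0$ at bounded energy by moving the
particle deep into the wedge.

In a general triple we shall obtain the same features, with a partial isometry in
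place of the isometry. We write $O(n^{-\infty})$ for a sequence that decays faster
than every power of $n$.
\begin{Prop}\label{creation}
Let $(\M,U,\Om)$ be a non-trivial Borchers triple and $\delta>0$. There are
constants $\gamma,E>0$ and, for all large $n$, a contraction $v_n\in\M$ and a
number $\la_n=e^{-\nu_n}$ such that, with $\xi_n=v_n\Om$ and $\rho_n=\|\xi_n\|$,
we have $\nu_n\geq\gamma n$, $\rho_n^2\geq\gamma/n$ and
\begin{itemize}
\item[$(i)$] $\|\xi_n-\la_n^{-1/2}\Om v_n\|
=\|(1-e^{-(K-\nu_n)/2})\xi_n\|\leq\delta\rho_n$;
\item[$(ii)$] $\la_n^{-1}\big(\|v_n^*\Om\|^2-\|v_nv_n^*\Om\|^2\big)
\leq\delta^2\rho_n^2$;
\item[$(iii)$] $\|\chi(P_0>E)\xi_n\|\leq\delta\rho_n$;
\item[$(iv)$] the norm distance from $v_n$ to $\M(\sqrt n,\sqrt n)$ is
$O(n^{-\infty})$.
\end{itemize}
\end{Prop}
To obtain $(ii)$ without losing the other properties we use a smooth version of
the integration over spectral levels of Connes and St\o rmer \cite{CS}. Given
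$0<\theta<1$, fix a smooth odd non-decreasing function $g$ with $g=0$ on $[0,1]$
and $g=1$ on $[1+\theta,\infty)$. For $x\in\M$ with polar decomposition $x=v|x|$
and for $s>0$, set
$$
x_s=v\,g(s^{-1/2}|x|).
$$
This is a contraction in the von Neumann algebra generated by $x$, and $x_s=0$
for $s\geq\|x\|^2$. For $x,x'\in\M$ and $\la>0$ put
$$
d_\la(x,x')^2=\|x\Om-\la^{-1/2}\Om x'\|^2+\|x'\Om-\la^{-1/2}\Om x\|^2 .
$$
\begin{Lemma}\label{levels}
There is a constant $C$, depending only on $g$, such that
\begin{itemize}
\item[$(i)$] $\int_0^\infty\|x_s\Om\|^2ds\geq\frac14\|x\Om\|^2$ and
$\int_0^\infty(\|x_s^*\Om\|^2-\|x_sx_s^*\Om\|^2)ds\leq2\theta\|x^*\Om\|^2$;
\item[$(ii)$] $\|x_s-x'_s\|\leq Cs^{-1/2}\|x-x'\|$;
\item[$(iii)$] $\int_0^\infty d_\la(x_s,x'_s)^2ds\leq C\,d_\la(x,x')^2$.
\end{itemize}
\end{Lemma}
\begin{proof}
$(i)$: For $t\geq0$ we have $\int_0^\infty g(t/\sqrt s)^2ds\geq t^2(1+\theta)^{-2}$
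and
$$
\int_0^\infty(g^2-g^4)(t/\sqrt s)\,ds\leq t^2\big(1-(1+\theta)^{-2}\big)
\leq2\theta t^2 .
$$
Integrate against the spectral measures of $|x|$ and $|x^*|$ in $\Om$.

$(ii)$: Let $X=\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$, and
define $X'$ likewise. As $g$ is odd,
$g(X/\sqrt s)=\left(\begin{smallmatrix}0&x_s\\x_s^*&0\end{smallmatrix}\right)$.
Write $g'(t)=\int e^{iut}\varphi(u)du$ with $\varphi\in L^1(\RR)$. Then
$g(t)=\int(iu)^{-1}(e^{iut}-1)\varphi(u)du$, and $(ii)$ follows from
$\|e^{iuX}-e^{iuX'}\|\leq|u|\,\|X-X'\|$.

$(iii)$: For $t\neq0$ the function $s\mapsto\partial_t\,g(t/\sqrt s)$ has squared
$L^2$-norm $2\int_0^\infty g'(u)^2u^{-1}du$, which does not depend on $t$. By
Minkowski's inequality,
\begin{equation}\label{scalar}
\int_0^\infty|g(t/\sqrt s)-g(t'/\sqrt s)|^2ds\leq C|t-t'|^2,\qquad t,t'\in\RR .
\end{equation}
On the Hilbert space of $2\times2$ matrices with entries in $\H$, left
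multiplication by $X$ and right multiplication by $X'$ are commuting selfadjoint
operators. For $\Psi=\mathrm{diag}(\la^{-1/2}\Om,\Om)$ we have
$$
\|X\Psi-\Psi X'\|^2=\|x\Om-\la^{-1/2}\Om x'\|^2+\|\la^{-1/2}x^*\Om-\Om x'^*\|^2
=d_\la(x,x')^2,
$$
as one sees by applying $J$ to the last vector. The same holds for $x_s$ and
$x'_s$. Now integrate (\ref{scalar}) against the joint spectral measure in $\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{creation}]
Choose a contraction $z\in\M$ such that $\psi=z\Om$ is not in the kernel of $P_0$.
Put $a_n=(n,n)$, $z_n=\alpha_{a_n}(z)$ and $\psi_n=z_n\Om$. By (\ref{shift}),
$$
(\psi_n,e^{-itK/n}\psi_n)=(\psi,U(\Lambda(t/n)a_n-a_n)\Delta^{it/n}\psi)
\longrightarrow(\psi,e^{-2\pi itP_0}\psi).
$$
So the spectral measure of $K/n$ in $\psi_n$ converges weakly to that of
$2\pi P_0$ in $\psi$. Hence there are $m>0$ and compact intervals
$I_0\subset I\subset(0,\infty)$, with $I_0$ in the interior of $I$, such that
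$\|\chi(K\in nI_0)\psi_n\|^2\geq2m$ for large $n$.

Let $f$ be the centred Gaussian probability density of variance $\tau^2\geq1$. Put
$F(u)=e^{-\tau^2u^2/2}$ and $Z=\int F(u)^2du$. For $\nu\in\RR$ define the
contraction
$$
x^\nu=\int f(t)e^{i\nu t}\sigma_t(z_n)\,dt\in\M,\qquad x^\nu\Om=F(K-\nu)\psi_n .
$$
For fixed $\tau$ and large $n$ we have $\int_{nI}F(u-\nu)^2d\nu\geq Z/2$ for all
$u\in nI_0$, so
\begin{equation}\label{mass}
\int_{nI}\|x^\nu\Om\|^2d\nu\geq mZ .
\end{equation}

For $x\in\M$ and a parameter $\eta>0$ set
$$
e_\nu(x)=\|x\Om-e^{\nu/2}\Om x\|,\qquad
D(x)^2=\sum_\pm\frac1\eta\int_0^\eta\|(e^{itP_\pm}-1)x\Om\|^2dt .
$$
By the spectral theorem,
\begin{align*}
\int_\RR e_\nu(x^\nu)^2d\nu&\leq\int(1-e^{-u/2})^2F(u)^2du=:\e_1Z,\\
\int_\RR e^\nu\|(x^\nu)^*\Om\|^2d\nu&\leq\int e^{-u}F(u)^2du\leq2Z,
\end{align*}
and $\e_1\to0$ as $\tau\to\infty$. By Plancherel's theorem,
$$
\int_\RR\|(U(b)-1)x^\nu\Om\|^2d\nu
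=2\pi\int f(t)^2\|(U(\Lambda(-t)b)-1)\psi\|^2dt .
$$
The right side does not depend on $n$ and tends to $0$ as $b\to0$. Thus
$\int D(x^\nu)^2d\nu=\e_2Z$, where $\e_2$ does not depend on $n$ and, for fixed
$\tau$, tends to $0$ as $\eta\to0$.

Let $\la=e^{-\nu}$ and $b\in\overline W$. Then $\alpha_b(x)_s=\alpha_b(x_s)$, and
(\ref{right}) gives
$$
d_\la(x,\alpha_b(x))=\sqrt2\,\|U(b)x\Om-\la^{-1/2}\Om x\| .
$$
The last norm equals $e_\nu(x)$ for $b=0$, and in general it differs from
$\|(U(b)-1)x\Om\|$ by at most $e_\nu(x)$. Applying Lemma \ref{levels} $(iii)$ with
$b=0$, $b=(t,0)$ and $b=(0,t)$, we get
$$
\int_0^\infty e_\nu(x_s)^2ds\leq Ce_\nu(x)^2,\qquad
\int_0^\infty D(x_s)^2ds\leq4CD(x)^2+12Ce_\nu(x)^2 .
$$
Therefore the non-negative function
$$
\Phi(\nu,s)=e_\nu(x^\nu_s)^2
+e^\nu\big(\|(x^\nu_s)^*\Om\|^2-\|x^\nu_s(x^\nu_s)^*\Om\|^2\big)+D(x^\nu_s)^2
$$
has integral at most $(4\theta+13C\e_1+4C\e_2)Z$ over $\RR\times(0,\infty)$. We
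choose first $\theta$, which fixes $C$, then $\tau$, and then $\eta$, so that this
is at most $\delta^2mZ/8$. These choices do not depend on $n$. By (\ref{mass}) and
Lemma \ref{levels} $(i)$,
$$
\int_{nI}\int_0^1\big(\|x^\nu_s\Om\|^2-\delta^{-2}\Phi(\nu,s)\big)\,ds\,d\nu
\geq mZ/8 .
$$
Put $s_n=mZ/(16n|I|)$. The integrand is at most $1$, so the strip $s<s_n$
contributes at most $mZ/16$. Hence the integrand is at least $s_n$ at some point
$(\nu_n,s)$ with $\nu_n\in nI$ and $s\geq s_n$. Let $v_n=x^{\nu_n}_s$. Then
$\rho_n^2\geq s_n$ and $\Phi(\nu_n,s)\leq\delta^2\rho_n^2$. This gives the bounds
on $\nu_n$ and $\rho_n$, as well as $(i)$ and $(ii)$. By (\ref{tail}) it also gives
$(iii)$ with $E=4/\eta$.

Finally, $\sigma_t(z_n)\in\M(\sqrt n,\sqrt n)$ for $|t|\leq(\log n)/4\pi$.
Restricting the integral that defines $x^{\nu_n}$ to this interval changes it by
$O(n^{-\infty})$ in norm, because $f$ is Gaussian. As $s\geq s_n$, property $(iv)$
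follows from Lemma \ref{levels} $(ii)$.
\end{proof}

\section{Bell correlations at any distance. Examples from free probability}
We can now prove our main result.
\begin{Thm}\label{main}
If $(\M,U,\Om)$ is a non-trivial Borchers triple, then $\beta(\M(a),\M')>1$ for
every $a\in W$.
\end{Thm}
\begin{proof}
Fix $a\in W$ and apply Proposition \ref{creation} with $\delta=1/200$. We drop the
index $n$, and all asymptotic notation refers to $n\to\infty$. Note that $\la$ is
$O(n^{-\infty})$ and that $1/n=o(\rho)$. We construct the three operators of Lemma
\ref{test} in turn.

\smallskip\noindent\emph{The operator $y$.} Let $k(t)=(2\pi)^{-1/2}e^{-t^2/2}$ and
$$
x=\int k(t)e^{i\nu t}\sigma_t(v)\,dt,\qquad
\tilde x=\int k(t+\tfrac i2)e^{i\nu t}\sigma_t(v)\,dt .
$$
Then $\|x\|\leq1$ and
$$
x\Om=e^{-(K-\nu)^2/2}\xi,\qquad
\tilde x\Om=e^{-(K-\nu)/2}x\Om=\la^{-1/2}\Om x .
$$
By (\ref{elem}) and property $(i)$, $\|x\Om-\xi\|\leq4\delta\rho$.

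Property $(i)$ gives $\la^{-1/2}\|v^*\Om\|\geq(1-\delta)\rho$, and then $(ii)$
gives $\la^{-1/2}\|vv^*\Om\|\geq(1-2\delta)\rho$. Multiplying the vector in $(i)$
on the right by $v^*$, we find $\|\xi v^*\|\geq(1-3\delta)\rho$. The vector
$\Om v^*v$ has norm at most $\rho$, so
$$
\rho\,\|x^*\xi\|\geq|(\Om v^*v,x^*\xi)|=|((x\Om)v^*v,\xi)|
\geq\|\xi v^*\|^2-4\delta\rho^2\geq(1-10\delta)\rho^2 .
$$
Hence $y=(1-\delta)Jx^*J\in\M'$ satisfies
\begin{equation}\label{y}
\|y\|\leq1-\delta,\qquad\|yJ\xi\|\geq(1-11\delta)\rho,\qquad
y\Om=(1-\delta)\la^{1/2}\tilde x\Om .
\end{equation}

\smallskip\noindent\emph{The operator $c$.} Choose $t_0\in(0,1]$ such that both
coordinates of $\Lambda(t)a-a$ have modulus at most $\delta/E$ for
$0\leq t\leq t_0$. This choice does not depend on $n$. For these $t$, property
$(iii)$ gives $\|(U(\Lambda(t)a-a)-1)\xi\|\leq3\delta\rho$. By (\ref{shift}),
(\ref{elem}) and $(i)$,
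$$
\|(e^{-it(K_{-a}-\nu)}-1)\xi\|\leq3\delta\rho+\|(e^{-it(K-\nu)}-1)\xi\|
\leq7\delta\rho .
$$
Since $J\Delta_aJ=e^{K_{-a}}$, inequality (\ref{tail}) yields
$$
\|\chi(\Delta_a>e^{\nu+2/t_0})J\xi\|=\|\chi(K_{-a}>\nu+2/t_0)\xi\|
\leq7\delta\rho .
$$
Put $R=\delta^{-1}e^{2/t_0}$, a constant independent of $n$, and $\mu=R/\la$. We
apply Theorem \ref{known} $(ii)$ to $\M(a)$ and to $JvJ\in\M'\subset\M(a)'$. It
provides a contraction $c\in\M(a)$ such that the vector
$\zeta=\mu^{1/2}c\Om$ equals $\mu(\Delta_a+\mu)^{-1}J\xi$. Thus
$$
\|\zeta-J\xi\|=\|\Delta_a(\Delta_a+\mu)^{-1}J\xi\|\leq8\delta\rho .
$$
By (\ref{y}), for every $0<\kappa\leq\delta$,
$$
\|\zeta\|\leq(1+8\delta)\rho,\qquad\|y\zeta\|\geq(1-19\delta)\rho,\qquad
\|(y-\kappa)\zeta\|\geq(1-21\delta)\rho .
$$
As $2(1-21\delta)^2-(1+8\delta)^2>1/2$, we obtain
\begin{equation}\label{gain}
\|yc\Om\|^2+\|(y-\kappa)c\Om\|^2-\|c\Om\|^2>\frac{\la\rho^2}{2R}.
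\end{equation}

\smallskip\noindent\emph{The projection $q$.} Since $|k(t+\frac i2)|=e^{1/8}k(t)$,
we have
$$
\|\tilde x\|\leq e^{1/8},\qquad\|\tilde x\Om\|\leq2\rho,\qquad
\|\tilde x^*\Om\|\leq2\|v^*\Om\|=O(\la^{1/2}).
$$
In the integral defining $\tilde x$, replace $v$ by an approximant in
$\M(\sqrt n,\sqrt n)$ given by $(iv)$, and restrict to $|t|\leq(\log n)/8\pi$. The
resulting operator $w$ belongs to $\M(n^{1/4},n^{1/4})$, and
$\|w-\tilde x\|=O(n^{-\infty})$. For large $n$, therefore, $w\in\M(a)$ and
$\|w\|\leq2$. Moreover $\|w^*\Om\|=O(n^{-\infty})$.

Let $r=\chi(ww^*>n^{-2})$. Then $\|r\Om\|\leq n\|w^*\Om\|$ and
$\|(1-r)w\|\leq1/n$, and both bounds are $o(\rho)$. Put $w_0=rw(1-r)$ and
$T=w_0-w_0^*$. The operator $T\in\M(a)$ is skew-adjoint, and
$$
\|T\|\leq2,\qquad rT=w_0,\qquad w_0\Om=\tilde x\Om+o(\rho),\qquad
T\Om=\tilde x\Om+o(\rho).
$$
Set $\e=1/(10\sqrt R)$ and define the projection
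$$
q=e^{-\e T}re^{\e T}\in\M(a).
$$
We have $\|e^{\e T}\Om-\Om-\e T\Om\|\leq\e^2\|T\Om\|$ and
$\|e^{-\e T}-1\|\leq2\e$. Hence
$$
\|q\Om-\e w_0\Om\|\leq\|r\Om\|+\e^2\|T\Om\|+2\e^2\|w_0\Om\|,
$$
and so $\|q\Om-\e\tilde x\Om\|\leq6\e^2\rho+o(\rho)$.

\smallskip
To conclude, take $\kappa=(1-\delta)\la^{1/2}/\e$. For large $n$ we have
$\kappa\leq\delta$, hence $\|y\|+\kappa\leq1$. By (\ref{y}),
$$
\|y\Om-\kappa q\Om\|^2=\kappa^2\|\e\tilde x\Om-q\Om\|^2
\leq\la\rho^2(6\e+o(1))^2=\Big(\frac{0.36}{R}+o(1)\Big)\la\rho^2 .
$$
For large $n$ this is smaller than the right side of (\ref{gain}), and Lemma
\ref{test} applies.
\end{proof}

Consider now an isotonous, translation covariant net $O\mapsto\A(O)$ of von Neumann
algebras on the double cones of Minkowski space of dimension $d\geq2$. We assume
that the translations are non-trivial, satisfy the spectrum condition and fix $\Om$.
The algebra of a wedge is the one generated by the double cones with closure in that
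wedge. Let $W_R=\{x^1>|x^0|\}$, let $W_L=-W_R$, and let $e_1$ be the unit vector of
the $x^1$-axis.
\begin{Cor}\label{local}
Assume that $\Om$ is cyclic for $\A(W_R)$ and $\A(W_L)$, and that
$\A(W_L)=\A(W_R)'$. For every $L>0$ there are double cones $O_1\subset W_R+Le_1$ and
$O_2\subset W_L$ with
$$
\beta(\A(O_1),\A(O_2))>1 .
$$
In particular this holds for the free scalar field of mass $m>0$.
\end{Cor}
\begin{proof}
The algebra $\M=\A(W_R)$, the translations in the $(x^0,x^1)$-plane and $\Om$ form a
non-trivial Borchers triple, and $\M(L,L)=\A(W_R+Le_1)$. Theorem \ref{main} gives
four observables that violate the inequality. Each of the two wedge algebras is
generated by an increasing sequence of double cone algebras. By Kaplansky's density
theorem the four observables are strong limits of selfadjoint contractions from these
algebras, so the strict inequality persists. The free field satisfies the hypotheses
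by the Reeh--Schlieder theorem and \cite{BW}.
\end{proof}
\noindent\emph{Remark.} The CHSH expression is affine and weakly continuous in each
observable. One may therefore replace the four observables, one at a time, by extreme
points, that is by observables with values $\pm1$.

\subsection{Boltzmann statistics and commuting operator correlations}
Fix finite sets of settings and outcomes. A \emph{commuting operator correlation} is
an array
$$
p(i,j|x,y)=(\Psi,A^x_iB^y_j\Psi),
$$
where $\Psi$ is a unit vector, the $A^x_i$ and $B^y_j$ are positive operators with
$\sum_iA^x_i=\sum_jB^y_j=1$, and every $A^x_i$ commutes with every $B^y_j$. We call it
a \emph{vacuum correlation of} $(\A,\B)$ if it has such a realization with $\Psi=\Om$,
$A^x_i\in\A$ and $B^y_j\in\B$.

We modify the models of \cite{DLR} by inserting coefficients from an arbitrary algebra
between the particles, as in \cite{S2}. Free products of Borchers triples were studied
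in \cite{LTU}. A plain free product with an algebra fixed by the translations would have
a degenerate vacuum. We avoid this by keeping only the products $s(h)ps(k)$, which are
familiar from the free compound Poisson law \cite{NS}.

Let $\H^{(1)}$ be the one-particle space of the $U(1)$-current, with its standard
subspaces $H^{(1)}(\RR_\pm)$ and its translation group $e^{itP}$, where $P$ is positive
and injective. Put
$$
\H_1=\H^{(1)}\oplus\H^{(1)},\qquad H=H^{(1)}(\RR_+)\oplus H^{(1)}(\RR_-),\qquad
u(a)=e^{ia_+P}\oplus e^{-ia_-P}.
$$
Then $u(a)H\subset H$ for $a\in\overline W$. The dilations of the two summands preserve
$H$ and rescale $a_+$ and $a_-$ independently.
\begin{Prop}\label{model}
Let $\Q$ be a von Neumann algebra with separable predual. There is a Borchers triple
$(\M,U,\Om)$ on a separable Hilbert space such that
\begin{itemize}
\item[$(i)$] the multiples of $\Om$ are the only $U$-invariant vectors, and $\M$ is a
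factor of type III$_1$;
\item[$(ii)$] for $a,b\in W$ there is a unitary that fixes $\Om$, normalizes $\M$ and
carries $\M(b)$ onto $\M(a)$;
\item[$(iii)$] there is a normal conditional expectation from $\M$ onto a copy of $\Q$.
\end{itemize}
\end{Prop}
\begin{proof}
Let $\Q$ act on $L^2(\Q)$ with a cyclic and separating unit vector $\Om$, and set
$$
\K=\bigoplus_{n\geq0}L^2(\Q)\otimes(\H_1\otimes L^2(\Q))^{\otimes n}.
$$
We regard $\Om$ as a vector in the summand $n=0$. Let $\Q$ act on the first tensor factor
and $\Q'$ on the last. Define $\ell(h)\zeta=\Om\otimes h\otimes\zeta$ and
$r(h)\zeta=\zeta\otimes h\otimes\Om$, and put $s(h)=\ell(h)+\ell(h)^*$,
$d(h)=r(h)+r(h)^*$. Then $\Q$ commutes with $\Q'$ and with $d(k)$, and $\Q'$ commutes with
$s(h)$. As in \cite{DLR}, $[s(h),d(k)]$ is $2i\,\mathrm{Im}(h,k)$ times the projection onto
$\mathbb C\Om$.

So the algebra $\N$ generated by $\Q$ and $s(H)$ commutes with $\Q'$ and with $d(H')$,
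where $H'$ is the symplectic complement of $H$. The latter operators have $\Om$ as a cyclic
vector, hence $\Om$ is separating for $\N$. The compression of an element of $\N$ to the
summand $n=0$ commutes with $\Q'$. This defines a normal conditional expectation
$E_0:\N\to\Q$.

Let $\M\subset\N$ be generated by the operators
$$
s(h)\,p\,s(k),\qquad h,k\in H,\quad p\in\Q .
$$
Consider the closed subspace of $\K$ spanned by the tensors with $n$ even whose first,
third, fifth, \dots\ $L^2(\Q)$-factors equal $\Om$. It is the full Fock space
$$
\H=\F\big(\H_1\otimes L^2(\Q)\otimes\H_1\big).
$$
On it, $\ell(h)p\ell(k)$ creates $h\otimes p\Om\otimes k$, the operator
$\ell(h)^*p\ell(k)^*$ is an annihilation operator, $\ell(h)p\ell(k)^*$ acts on the first
particle, and $\ell(h)^*p\ell(k)$ is a scalar. Thus $\H$ is $\M$-invariant, and induction on
the particle number shows that $\M\Om$ is dense in $\H$. We restrict $\M$ to $\H$, which is a
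faithful representation. Let $U(a)$ act as $u(a)$ on each factor $\H_1$ and trivially on
$L^2(\Q)$. This gives a Borchers triple, and the dilations, acting in the same way, give
$(ii)$.

The energy is injective on $\H_1$, so $\mathbb C\Om$ is the kernel of $P_0$. If a vector
$\zeta$ is fixed by $\Delta^{it}$ and $b$ is lightlike, then
$\|U(b)\zeta-\zeta\|=\|U(\Lambda(t)b)\zeta-\zeta\|$ tends to $0$ as $t\to+\infty$ or as
$t\to-\infty$. Hence $\zeta\in\mathbb C\Om$. The vacuum state thus has trivial centralizer,
and this implies that $\M$ is a factor of type III$_1$ \cite{Lo}.

For $(iii)$, take a non-zero $h\in H$ and put $s=s(h)$. Its distribution in the faithful
vacuum state is semicircular, so $V=\mathrm{sign}(s)$ is a selfadjoint unitary in $\N$. We
have $|s|=(s^2)^{1/2}\in\M$, and
$$
(|s|+1/n)^{-1}\,sps\,(|s|+1/n)^{-1}\longrightarrow VpV
$$
strongly. So $V\Q V\subset\M$, and $x\mapsto VE_0(VxV)V$ is the required expectation.
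\end{proof}

\begin{Thm}\label{universal}
There is a Borchers triple with unique vacuum such that, for every $a\in W$ and all finite
sets of settings and outcomes, the vacuum correlations of $(\M(a),\M')$ are dense in the set
of all commuting operator correlations.
\end{Thm}
\begin{proof}
Choose a sequence of correlations that contains a dense subset for every choice of settings
and outcomes. Realize each on a separable Hilbert space, and let $\Q_n$ be the von Neumann
algebra generated by the operators $A^x_i$ of the $n$-th one. Apply Proposition \ref{model}
to $\Q=\bigoplus_n\Q_n$. We identify $\Q$ with its copy in $\M$ and denote the expectation by
$E$. It suffices to approximate the $n$-th correlation $p$, with data
$(\Psi_n,A^x_i,B^y_j)$.

Add $1-1_{\Q_n}$ to one outcome of each setting, so that $\sum_iA^x_i=1$ in $\M$. The
functionals $\varphi^y_j(z)=(\Psi_n,1_{\Q_n}E(z)B^y_j\Psi_n)$ on $\M$ are normal and positive,
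and $\varphi^y_j(A^x_i)=p(i,j|x,y)$. Their sum over $j$ is a state $\varphi$ independent of
$y$. Let $\Psi$ be the vector of $\varphi$ in the natural cone. As $\varphi^y_j\leq\varphi$,
there are positive $\tilde B^y_j\in\M'$ with $\varphi^y_j=(\Psi,\cdot\,\tilde B^y_j\Psi)$,
whose sum over $j$ is the projection onto $\overline{\M\Psi}$. Adding the complementary
projection to one outcome, we have realized $p$ by $(\Psi,A^x_i,\tilde B^y_j)$.

We now argue as in \cite{LSWW}. In a factor of type III$_1$ with separable predual, the
unitary orbit of a normal state is norm dense in the normal states \cite{CS}. By the
Powers--St\o rmer inequality, $\Psi$ is therefore a limit of vectors $wJwJ\Om$ with $w\in\M$
unitary. Conjugating the two families of operators by $w^*$ and $Jw^*J$, we approximate $p$ by
vacuum correlations of $(\M,\M')$. Since $\alpha_b(A)\to A$ strongly as $b\to0$, these are in
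turn approximated by vacuum correlations of $(\M(b),\M')$ with $b\in W$ small. By Proposition
\ref{model} $(ii)$, the latter are vacuum correlations of $(\M(a),\M')$.
\end{proof}
\noindent\emph{Remark.} By \cite{MIP}, some commuting operator correlation lies outside the
closure of the tensor product correlations. The same is then true of some vacuum correlation
of $(\M(a),\M')$, for every $a$. This cannot happen when the wedge algebra is hyperfinite,
cf.\ \cite{ScW}. We make no claim that the triple has observables in bounded regions; see
\cite{LTU,CL} for this difficulty in models from free probability.

\smallskip
The regions in Corollary \ref{local} are allowed to grow with their distance, which leaves the
following question.

\smallskip\noindent
\emph{Problem.} For the free massive field and a fixed double cone $O$, is
$\beta(\A(O),\A(O+Le_1))>1$ for all large $L$?

\end{document}
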